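\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Nonlinear instability of Penrose stable equilibria\\ of Vlasov-Maxwell systems in the classical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
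\maketitle

\begin{abstract}
A radial homogeneous equilibrium of the three-dimensional Vlasov-Poisson system has no growing mode, and under the strict Penrose condition its small Gevrey perturbations are Landau damped. We show that a finite speed of light $1/\eps$ destroys this stability as soon as the profile is not monotone. For every such compactly supported Gevrey profile $\mu$, we construct solutions of the relativistic Vlasov-Maxwell system that start $\eps^p$-close to $\mu$ in any given Sobolev norm, with a magnetic field of size $\eps$, and whose electric field becomes of order one in time $O(\eps^{-2}|\log\eps|)$. The proof uses a general shadowing theorem: an approximate solution with polynomial bounds and negligible error is close to an exact solution, with no stability assumption.
\end{abstract}

\section{Introduction}

For electrons moving in a fixed uniform background of ions, the relativistic Vlasov-Maxwell system reads
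\begin{equation}\label{VM}
\left\{\begin{aligned}
\partial_t f+\hat v\cdot\nabla_x f+(E+\eps\hat v\times B)\cdot\nabla_v f&=0,\\
\eps\partial_tB+\nabla\times E=0,\qquad \nabla\cdot E&=\rho-1,\\
-\eps\partial_tE+\nabla\times B=\eps j,\qquad \nabla\cdot B&=0,
\end{aligned}\right.
\end{equation}
where
$$\hat v=\frac{v}{\sqrt{1+\eps^2|v|^2}},\qquad \rho=\int_{\R^3}f\,dv,\qquad j=\int_{\R^3}\hat vf\,dv .$$
The position $x$ lies in $\T^3=(\R/2\pi\mathbb Z)^3$, with normalized measure, and $1/\eps$ is the speed of light. In the \emph{classical limit} $\eps\to0$ one expects the Vlasov-Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\nabla\Delta^{-1}(\rho-1).
\end{equation}
Convergence on bounded time intervals is due to Asano and Ukai \cite{AU}, Degond \cite{Deg} and Schaeffer \cite{Sch}. This paper is about long times, near a homogeneous equilibrium $\mu(v)$.

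\bigskip

When $\mu$ satisfies the Penrose instability criterion, Han-Kwan and Nguyen \cite{HKN} proved that perturbations of size $\eps^p$ in high Sobolev norms can produce a field of order one in time $O(|\log\eps|)$. This instability is inherited from a growing mode of \eqref{VP}. The instability theorems of \cite{GS,Bar,BEH} also start from a growing mode. None of them applies to a radial profile, since a radial profile in dimension three never satisfies the criterion.

For Penrose stable profiles, the available results point towards stability. Small analytic or Gevrey perturbations are Landau damped for \eqref{VP}, by the theorem of Mouhot and Villani \cite{MV} and its extensions \cite{BMM,GNR,IPWW}. The echo cascades of \cite{Bed,Luo} make Sobolev norms grow, but the field remains small. For \eqref{VM}, Han-Kwan, Nguyen and Rousset \cite{HKNR} obtained stability on times that are polynomial in $1/\eps$ and in the inverse size of the perturbation. On the whole space, Smith \cite{Smi} justified the limit uniformly in time for the linearization at the Poisson equilibrium. These works leave open whether an equilibrium that is stable for \eqref{VP} stays stable for \eqref{VM} at all times when $\eps$ is small.

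\bigskip

We show that it need not. \emph{Every compactly supported, Gevrey, radial profile that is not a nonincreasing function of $|v|$ is nonlinearly unstable in the classical limit}, and the charge density, the current and the electric field become of order one, exactly as in \cite{HKN}.

The seed is a uniform magnetic field of size $\eps$, which is invisible in the limit. It reverses phase mixing after one gyration, that is, after a time of order $\eps^{-2}$. The solution is therefore a sequence of short bursts of electric field, each of which is a scattering solution of \eqref{VP}. During one gyration, the relativistic dependence of the period on the energy displaces each particle by an amount of order one. Passing from one burst to the next is thus described by a return map, the nonlinear Landau scattering operator followed by a shear. We prove that $\mu$ is an unstable fixed point of this map.

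At the linear level, the two ingredients are known. The recurrence of Landau damped oscillations in a weak magnetic field is the explanation of the Bernstein-Landau paradox in \cite{BR,SS}; see \cite{BW} for a mathematical study of the linearized magnetized problem. Relativistic detuning is the source of the cyclotron maser instability \cite{Twi}. The point here is that the amplitude reached does not tend to zero with the magnetic field.

\bigskip

The return map yields an approximate solution of \eqref{VM} to all orders. The usual way to conclude, as in \cite{Gre,HKN}, is an energy estimate for the remainder, but the time interval is now far too long for this. Gevrey estimates do not apply directly either, since electromagnetic waves are undamped on the torus. We use a control argument instead. A very small population of ultra-relativistic electrons, added to the initial datum, cancels the low frequencies of the error, and the high frequencies are handled by velocity averaging. The result is a shadowing theorem that uses no stability property of the approximate solution.

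\section{Main results}

\begin{definition}[Admissible equilibria]
A profile $\mu(v)=m(|v|^2)$ is admissible if it is nonnegative and compactly supported, has integral one, and satisfies $|\hat\mu(\eta)|\le Ce^{-c|\eta|^{\gamma_0}}$ for some $c>0$ and $\gamma_0\in(\frac12,1)$.
\end{definition}

We write $\jp{v}=(1+|v|^2)^{1/2}$.

\begin{theorem}[Instability in the classical limit]\label{t-main}
Let $\mu$ be admissible and assume that $m'(q)>0$ for some $q>0$. There is $B_*>0$ with the following property. For all $S,S',p>0$ and all small $\eps>0$, there exist a time $t_\eps=O(\eps^{-2}|\log\eps|)$ and a smooth solution $(f^\eps,E^\eps,B^\eps)$ of \eqref{VM} on $[0,t_\eps]$, with $f^\eps\ge0$, such that
\begin{equation}\label{e-data}
\|\jp v^S(f^\eps(0)-\mu)\|_{H^S}+\|E^\eps(0)\|_{H^S}+\|B^\eps(0)-\eps B_*e_3\|_{H^S}\le\eps^p,
\end{equation}
while each of the quantities
\begin{equation}\label{e-growth}
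\|f^\eps(t_\eps)-\mu\|_{H^{-S'}},\qquad\|\rho^\eps(t_\eps)-1\|_{H^{-S'}},\qquad\|j^\eps(t_\eps)\|_{H^{-S'}},\qquad\|E^\eps(t_\eps)\|_{L^2}
\end{equation}
has a positive lower limit as $\eps\to0$.
\end{theorem}

\begin{remark}
If $\mu$ is as in the theorem, so is $L^{-3}\mu(v/L)$. For large $L$ this profile satisfies the strict Penrose stability condition, so it is asymptotically stable for \eqref{VP} in Gevrey spaces by \cite[Theorem 1.1]{IPWW}. On the other hand, the assumption on $m'$ cannot be dropped: decreasing profiles are stable by conservation of the energy and of the Casimirs \cite{Gar,KR}.
\end{remark}

\begin{remark}
The initial data converge to $(\mu,0,0)$ in $H^S$, but the magnetic field does so only at the rate $\eps$, and its flux is not zero. Since $\mu$ is radial, $(\mu,0,\eps B_*e_3)$ is itself stationary, so the instability is not a mere rotation of the profile. We make no claim about zero flux, or about a fixed speed of light.
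\end{remark}

The second result concerns \eqref{VM} with $\eps=1$ and with $\rho-1$ replaced by $\rho-\int_{\T^3}\rho\,dx$. We call this system (VM$_1$). A family of functions indexed by $\Lambda\to\infty$ is \emph{negligible} if it is $O(\Lambda^{-n})$ for every $n$, together with all its derivatives.

\begin{theorem}[Shadowing]\label{t-shadow}
Fix $R>0$. For large $\Lambda$, let $1\le T\le\Lambda$, let $F^a=(E^a,B^a)$ be a smooth field on $\R\times\T^3$, and let $f^a$ solve the Vlasov equation with this field on $[-1,T+1]$, with support in $\{|v|\le R\}$. Assume the following.
\begin{itemize}
\item[(i)] The derivatives of order $r\ge0$ of $F^a$ and $f^a$ are bounded by $C_r\Lambda^{r+1}$. So are the derivatives of order $r\ge1$ of the characteristic flow between any two times of $[-1,T+1]$, at all points within distance $1/\Lambda$ of the support of $f^a$.
\item[(ii)] The equations $\partial_tB^a+\nabla\times E^a=0$ and $\nabla\cdot B^a=0$ hold, and the other two Maxwell equations hold on $[0,T]$ up to negligible errors.
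\end{itemize}
Then, for all $S,p>0$ and all large $\Lambda$, there is a smooth solution $(f,F)$ of {\rm(VM$_1$)} on $[0,T]$, compactly supported in $v$ and possibly of variable sign, such that
$$\sup_{[0,T]}\Big(\|\jp v^S(f-f^a)\|_{H^S}+\|F-F^a\|_{H^S}\Big)\le\Lambda^{-p}.$$
Assume in addition:
\begin{itemize}
\item[(iii)] $f^a\ge0$, $E^a$ is odd and $B^a$ is even in $x$, and $|\partial_t^i\partial_x^\alpha F^a|\le C_{i,\alpha}\Lambda^{1+|\alpha|-\theta i}$ for some $\theta>0$.
\end{itemize}
Then one can take $f\ge0$, with $\iint(f-f^a)\,dxdv=\Lambda^{-n_*}$, where $n_*\ge p$ depends only on $S$ and $p$.
\end{theorem}

Theorem \ref{t-main} also has a consequence for the \emph{quasineutral} scaling
\begin{equation}\label{QN}
\left\{\begin{aligned}
\partial_t f+\hat v\cdot\nabla_x f+(E+\hat v\times B)\cdot\nabla_v f&=0,\\
\partial_tB+\nabla\times E=0,\qquad \eps^2\nabla\cdot E&=\rho-1,\\
-\eps^2\partial_tE+\nabla\times B=j,\qquad \nabla\cdot B&=0 .
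\end{aligned}\right.
\end{equation}
The limit $\eps\to0$ of \eqref{QN} holds for short times in analytic regularity \cite{GIRR}, and fails in arbitrarily short time near Penrose unstable profiles \cite{HKN}.

\begin{corollary}[Loss of quasineutrality]\label{c-QN}
Let $\mu$ be as in Theorem \ref{t-main} and let $S,p>0$. For all large integers $1/\eps$ there are smooth solutions of \eqref{QN}, with $f\ge0$ and data satisfying \eqref{e-data}, for which $\|f-\mu\|_{L^2}$, $\|\rho-1\|_{L^2}$, $\|j\|_{L^2}$ and $\eps\|E\|_{L^2}$ are bounded below independently of $\eps$ at a time $O(\eps^{-1}|\log\eps|)$.
\end{corollary}

Section \ref{s-classical} proves Theorem \ref{t-main}, using Theorem \ref{t-shadow} in the last step. Section \ref{s-shadow}, which is independent of it, proves Theorem \ref{t-shadow}. The corollary is proved in Section \ref{s-QN}.

\section{Instability in the classical limit}\label{s-classical}

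We set $\nu=\eps^2$ and $v=(u,v_\perp)\in\R\times\R^2$. We fix $\gamma\in(\frac12,\gamma_0)$, and $R$ such that $\mu$ is supported in $\{|v|\le R-3\}$. The word \emph{Gevrey} refers to the class of order $1/\gamma_0$. Thus the Fourier transform of a compactly supported Gevrey function is $O(e^{-C|\eta|^\gamma})$ for every $C$. All distribution functions in Sections \ref{ss-return}--\ref{ss-error} are supported in $\{|v|\le R\}$.

\subsection{The return map}\label{ss-return}

Let $k_0$ be a large integer and $b>0$; both are fixed in Lemma \ref{l-root}. Put
$$h=k_0^{-2},\qquad \omega=\pi\nu/b,\qquad s=k_0t,\qquad y=k_0x_1 .$$
We look for $f=f(s,y,v)$ and
$$E=k_0\,(\cE,-\partial_sa,0),\qquad \eps B=k_0\,(0,0,\omega+\partial_ya),$$
so that $B_*=\pi k_0/b$. We require $f$ to be even in $v_3$ and invariant under $(y,v)\mapsto(-y,-v)$, and $\cE,a$ to be odd in $y$. All the constructions below preserve these symmetries, under which $j_3$ and the mean of $j$ vanish. The homogeneous Maxwell equations then hold identically, and the others reduce to
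\begin{equation}\label{e-fields}
\partial_y\cE=h\Big(\rho-\int_\T\rho\,dy\Big),\qquad -\partial_y^2a=\nu\,(hj_2-\partial_s^2a).
\end{equation}

Let $(X,V)(s,z,v)$ be the characteristics for $\cE=a=0$, issued from $(z,v)$ at $s=0$. Then $V$ is the rotation of $v$ about $e_3$ by the angle $-\vartheta$, and
\begin{equation}\label{e-gyro}
X=z+\frac{u\sin\vartheta+v_2(1-\cos\vartheta)}{\omega},\qquad \vartheta=\frac{\omega s}{\sqrt{1+\nu|v|^2}} .
\end{equation}
The profile $F(s,z,v)=f(s,X,V)$ solves
\begin{equation}\label{e-profile}
\partial_sF+\big(\cE+\hat V_2\partial_ya,\;-\partial_sa-\hat V_1\partial_ya,\;0\big)\big|_{y=X}\cdot\nabla_VF=0,
\end{equation}
where $\nabla_V$ is expressed in the coordinates $(z,v)$. The Fourier coefficients of the moments are
\begin{equation}\label{e-moments}
(\rho,j_2)_\ell(s)=\iint(1,\hat V_2)\,F\,e^{-i\ell X}\,dzdv .
\end{equation}
The maps $X,V$ have Taylor expansions in $\nu$ whose coefficients are polynomial in $(s,v)$, and $(X,V)=(z+su,v)$ for $\nu=0$. At order zero we obtain the Vlasov-Poisson system
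\begin{equation}\label{e-VP1}
\partial_sF+\cE[\rho]\,\cD F=0,\qquad \rho_\ell(s)=\hat F(s,\xi_\ell(s))\quad(\ell\ne0).
\end{equation}
Here $\hat F(\xi)$, with $\xi=(\ell,\eta)\in\mathbb Z\times\R^3$, is the Fourier transform in $(z,v)$, and
$$\cD=\partial_u-s\partial_z,\qquad \xi_\ell(s)=(\ell,\ell se_1),\qquad \cE[\rho]=h\sum_{\ell\ne0}\frac{\rho_\ell(s)}{i\ell}e^{i\ell(z+su)} .$$

Let $\Sigma_\nu$ be the map $(X,V)$ at time $2\pi/\omega$. At that time $\vartheta=2\pi-\pi\nu|v|^2+O(\nu^2)$. Hence $\Sigma_\nu$ also has a Taylor expansion in $\nu$, with coefficients polynomial in $v$, and
$$\Sigma_0(z,v)=(z-\psi(v),v),\qquad \psi(v)=b\,|v|^2u .$$
The \emph{return map} sends $F(-\infty)$ to $F(+\infty)\circ\Sigma_0^{-1}$, where $F$ solves \eqref{e-VP1}. Note that $\mu\circ\Sigma_\nu=\mu$.

\subsection{Gevrey estimates}

Scattering operators for \eqref{VP} were constructed in \cite{BCGIR,IPWW}. We must iterate them many times, so we need a small loss of Gevrey radius with polynomial constants. We prove this for small $h$, by the method of \cite{BMM,GNR,IPWW}.

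For $A\ge1$ and $1\le\lambda\le2$, set
$$[\xi]=A|\ell|+\jp\eta,\qquad \|F\|_{A,\lambda}^2=\sum_\ell\int e^{2\lambda[\xi]^\gamma}|\hat F(\xi)|^2d\eta .$$
We also write $[\xi]$ for the associated Fourier multiplier. In this subsection, constants do not depend on $A$, on $\lambda$, or on the parameter $d$ introduced below. By concavity,
\begin{equation}\label{e-sub}
[\xi_1+\xi_2]^\gamma\le[\xi_1]^\gamma+[\xi_2]^\gamma-(1-\gamma)\min([\xi_1],[\xi_2])^\gamma .
\end{equation}
A translation of $\eta$ by $\eta'$ changes the weight by a factor at most $e^{2|\eta'|^\gamma}$. So multiplication by a Gevrey function of $v$ is bounded. Let $\chi(v)$ be a Gevrey cutoff equal to one for $|v|\le R$. Writing $F=\chi F$, we see that $e^{\lambda[\xi]^\gamma}|\hat F(\xi)|\le C\|F\|_{A,\lambda}$, and that $F\mapsto\partial_u\mu\int F\,dv_\perp$ is bounded.

Given $d>0$ with $\lambda-2d\ge1$, let
$$\lambda(s)=\lambda-c_0d\int_{-\infty}^s\jp{s'}^{-\gamma-\frac12}ds',$$
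where $c_0$ is such that $\lambda(+\infty)=\lambda-d$. Define
$$\|F\|_Y=\sup_s\|F(s)\|_{A,\lambda(s)},\qquad\|\rho\|_Z=\sup_{s,\,\ell\ne0}\jp s^3e^{\lambda(s)[\xi_\ell(s)]^\gamma}|\rho_\ell(s)| .$$
If $\partial_sF+\cE[\rho]\cD F=S$ and $F(-\infty)=F_-$, then
\begin{equation}\label{e-Volterra}
\hat F(s,\xi_k(s))=\hat F_-(\xi_k(s))+\int_{-\infty}^s\hat S(s',\xi_k(s))\,ds'-h\,\cB(\rho,F)_k(s),
\end{equation}
with
$$\cB(\rho,F)_k(s)=\sum_{\ell\ne0}\int_{-\infty}^s\rho_\ell(s')\,\frac{k(s-s')}{\ell}\,\hat F\big(s',\xi_k(s)-\xi_\ell(s')\big)\,ds' .$$
For $k\ne0$ we have $[\xi_k(s)]\ge|k|\jp s$, and so $(\lambda-\lambda(s))[\xi_k(s)]^\gamma\ge cd\jp s^{1/2}$. The first two terms on the right of \eqref{e-Volterra} therefore have $Z$-norms at most $Cd^{-6}\|F_-\|_{A,\lambda}$ and $C\int\|[\xi]^3S\|_{A,\lambda(s)}ds$.

\begin{lemma}\label{l-gevrey}
\begin{itemize}
\item[(a)] $\|\cB(\rho,\mu)\|_Z\le C\|\rho\|_Z$ and $\|\cB(\rho,F)\|_Z\le Cd^{-C}\|\rho\|_Z\|F\|_Y$.
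\item[(b)] $\|\cE[\rho]\cD F\|_{A,\lambda(s)}\le Ch\jp s^{-2}\|\rho\|_Z\,\|[\xi]F\|_{A,\lambda(s)}$.
\item[(c)] If $\|\rho\|_Z\le cd$, the solution of $\partial_sF+\cE[\rho]\cD F=S$, $F(-\infty)=F_-$, satisfies
$$\|F\|_Y\le2\|F_-\|_{A,\lambda}+2\int\|S\|_{A,\lambda(s)}ds .$$
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $F=\mu$ only $\ell=k$ contributes, and the norm of the operator is at most
$$C\sup_{k\ne0}\int_0^\infty\jp\tau^4e^{2|k\tau|^\gamma}|\hat\mu(k\tau e_1)|\,d\tau .$$
For the second bound put $\tau=s-s'$, $\xi_1=\xi_\ell(s')$ and $\xi_2=\xi_k(s)-\xi_1$. By \eqref{e-sub}, it suffices to bound
$$\sum_{\ell\ne0}\int_0^\infty\frac{\jp s^3}{\jp{s'}^3}\,\frac{|k|\tau}{|\ell|}\,e^{-(\lambda(s')-\lambda(s))[\xi_k(s)]^\gamma}\Big(e^{-c[\xi_1]^\gamma}+e^{-c[\xi_2]^\gamma}\Big)d\tau$$
by $Cd^{-C}$, uniformly in $k$ and $s$.

If $\tau\ge\jp s/2$, the first exponential is at most $e^{-cd|k|^\gamma\jp s^{1/2}}\le Cd^{-C}|k|^{-1}\jp s^{-4}$. Since $\tau\le2\jp s\jp{s'}$, what remains is integrable in $s'$, and it is summable in $\ell$ because $[\xi_1]\ge|\ell|$ and $[\xi_2]\ge|k-\ell|$.

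If $\tau\le\jp s/2$, then $\jp{s'}\sim\jp s$, and the first exponential is at most $e^{-\alpha\tau}$ with $\alpha=cd|k|^\gamma\jp s^{-1/2}$. As $\gamma\ge\frac12$,
$$|k|\alpha^{-2}\le Cd^{-2}\jp s .$$
This bounds $\int|k|\tau e^{-\alpha\tau}d\tau$ and settles the term with $e^{-c[\xi_1]^\gamma}$, since $[\xi_1]\ge c|\ell|\jp s$. For the other term we claim that
$$\tau e^{-\alpha\tau}\le C(d^{-2}+[\xi_2]).$$
The velocity frequency of $\xi_2$ is $k\tau+(k-\ell)s'$. If $\ell=k$, this gives $\tau\le[\xi_2]$. If $\ell\ne k$, it gives $\jp{s'}\le|k|\tau+2[\xi_2]$, hence $\tau\le C(|k|\tau^2\jp s^{-1}+[\xi_2])$, and the claim follows. Finally $|k/\ell|\le[\xi_2]$, and $[\xi_2]^2e^{-c[\xi_2]^\gamma}$ has bounded integral in $s'$ and sum in $\ell$.

(b) Let $w(\xi)=e^{\lambda(s)[\xi]^\gamma}$, and now $\xi_1=\xi_\ell(s)$ and $\xi=\xi_1+\xi_2$. The symbol of $\cD$ at $\xi_2$ is at most $\jp s[\xi_2]$, and
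$$w(\xi)\le w(\xi_1)w(\xi_2)\big(e^{-c[\xi_1]^\gamma}+e^{-c[\xi_2]^\gamma}\big).$$
The first term is summable in $\ell$. For the second we use Young's inequality in the spatial frequency, the sequence $1/\ell$ being square summable.

(c) The operator $\cE[\rho]\cD$ is skew-adjoint, so only the commutator, with kernel $w(\xi)-w(\xi_2)$, enters the energy estimate. Where $[\xi_1]\le[\xi_2]/2$,
$$[\xi_2]\,|w(\xi)-w(\xi_2)|\le C[\xi]^{\gamma/2}[\xi_2]^{\gamma/2}w(\xi_1)w(\xi_2)e^{-c[\xi_1]^\gamma}.$$
Elsewhere the left-hand side is at most $Cw(\xi_1)w(\xi_2)e^{-c[\xi_2]^\gamma}$. Summing as in (b), we get, in the norm $\|\cdot\|_{A,\lambda(s)}$,
$$\frac12\frac d{ds}\|F\|^2\le\big(\lambda'(s)+C\jp s^{-2}\|\rho\|_Z\big)\|[\xi]^{\gamma/2}F\|^2+C\jp s^{-2}\|\rho\|_Z\|F\|^2+\|S\|\|F\| .$$
The first bracket is negative if $\|\rho\|_Z\le cd$, and Gronwall's lemma concludes. The computation is justified by a frequency truncation of the equation.
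\end{proof}

From now on $h$ is so small that $h\cB(\cdot,\mu)$ has norm at most $\frac12$ on $Z$. Let $g^{\rm lin}$ denote the solution of the linearization of \eqref{e-VP1} at $\mu$ with $g^{\rm lin}(-\infty)=g_-$, and put $\cS g_-=g^{\rm lin}(+\infty)$.

\begin{proposition}[One burst]\label{p-burst}
Assume $\lambda-2d\ge\frac32$. Let $g_-$ be supported in $\{|v|\le R-1\}$, with $\delta=\|g_-\|_{A,\lambda}\le cd^{C}$.
\begin{itemize}
\item[(i)] There is a solution $\mu+g$ of \eqref{e-VP1} on $\R$ with $g(-\infty)=g_-$ and
$$\|g\|_Y+\|\rho\|_Z\le Cd^{-C}\delta,\qquad\sup_s\|g(s)-g^{\rm lin}(s)\|_{A,\lambda-2d}\le Cd^{-C}\delta^2 .$$
Velocities change by at most $Cd^{-C}\delta$ along its characteristics.
\item[(ii)] Lower all radii by a number in $[\frac14,\frac12]$. Let $F_-$ and $S(s)$ be supported in the supports of $\mu+g_-$ and $\mu+g(s)$, and put $\cN=\|r\|_Z+\int\|[\xi]^3S\|_{A,\lambda(s)}ds$. The linear problem
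$$\partial_sF+\cE[\rho]\cD F+\cE[\varrho]\cD(\mu+g)=S,\qquad\varrho_\ell=\hat F(s,\xi_\ell(s))+r_\ell,\qquad F(-\infty)=F_-,$$
has a solution, and in the lowered norms
$$\|F\|_Y+\|\varrho\|_Z\le Cd^{-C}(\|F_-\|_{A,\lambda}+\cN),$$
$$\|F(+\infty)-\cS F_-\|_{A,\lambda-2d}\le Cd^{-C}(\delta\|F_-\|_{A,\lambda}+\cN).$$
\end{itemize}
\end{proposition}

\begin{proof}
(i) Given $\rho$, solve $\partial_sg+\cE[\rho]\cD g=-\cE[\rho]\partial_u\mu$ with $g(-\infty)=g_-$. By Lemma \ref{l-gevrey}(b),(c), $\|g\|_Y\le C(\delta+\|\rho\|_Z)$. The density of $g$ is
$$\hat g_-(\xi_k(s))-h\cB(\rho,\mu)-h\cB(\rho,g).$$
By (a), the map from $\rho$ to this density preserves a ball of radius $Cd^{-6}\delta$ in $Z$. This ball is weak-$*$ compact. The map is weak-$*$ continuous on it, because weak-$*$ convergence of $\rho$ implies local uniform convergence of the characteristics. The Schauder-Tychonoff theorem gives a fixed point.

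The difference of densities solves $(I+h\cB(\cdot,\mu))(\rho-\rho^{\rm lin})=-h\cB(\rho,g)$, so it is $O(d^{-C}\delta^2)$ in $Z$. Moreover
$$\partial_s(g-g^{\rm lin})=-\cE[\rho-\rho^{\rm lin}]\partial_u\mu-\cE[\rho]\cD g .$$
We integrate this using (b) with radius $\lambda(s)-d$, which absorbs the factor $[\xi]$.

(ii) In the lowered norms $\|[\xi](\mu+g)\|_Y\le C$ and $\|[\xi]g\|_Y\le Cd^{-C}\delta$. Given $\varrho$, the transport equation has a solution with $\|F\|_Y\le C(\|F_-\|_{A,\lambda}+\cN+\|\varrho\|_Z)$. By \eqref{e-Volterra}, the equation for $\varrho$ is
$$\varrho=(\text{data})-h\cB(\varrho,\mu)-h\cB(\varrho,g)-h\cB(\rho,F),$$
and the right-hand side is a contraction in $\varrho$. The last estimate follows as in (i), since every term absent from the linearization at $\mu$ contains $g$, $\rho$, $S$ or $r$.
\end{proof}

\subsection{Linear instability of the return map}

The linearized return map is $Lg=(\cS g)\circ\Sigma_0^{-1}$. To compute it, let $g_\ell(v)$ be the Fourier coefficients of $g_-$ in $z$, and put $G_\ell(u)=\int g_\ell\,dv_\perp$. The linearized form of \eqref{e-Volterra} is a convolution equation, solved by
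\begin{equation}\label{e-rholin}
\rho^{\rm lin}_\ell(s)=\int\frac{G_\ell(u)}{D_\ell(u)}e^{-i\ell us}du,\qquad D_\ell(u)=1+h\int_0^\infty\tau\,\hat\mu(\ell\tau e_1)e^{i\ell u\tau}d\tau .
\end{equation}
Integrating $\partial_sg^{\rm lin}=-\cE[\rho^{\rm lin}]\partial_u\mu$ gives $(Lg)_0=g_0$ and
\begin{equation}\label{e-L}
(Lg)_\ell=e^{i\ell\psi}\big(g_\ell+c_\ell(u)\,\partial_u\mu\,G_\ell\big),\qquad c_\ell=\frac{2\pi ih}{\ell|\ell|D_\ell}\qquad(\ell\ne0).
\end{equation}
For fixed $\ell$ and $u$, a number $\theta$ with $|\theta|>1$ is an eigenvalue of \eqref{e-L} exactly when
$$\Delta_\ell(\theta,u):=1-\int g_{\ell,\theta}\,dv_\perp=0,\qquad g_{\ell,\theta}=c_\ell\,\partial_u\mu\,\frac{e^{i\ell\psi}}{\theta-e^{i\ell\psi}},$$
and $g_{\ell,\theta}$ is then the eigenfunction.

\begin{lemma}\label{l-root}
There are $b>0$ and an arbitrarily large $k_0$ such that $\Delta_1(\cdot,u)$ has a root with $|\theta|>1$, for some $u$.
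\end{lemma}

\begin{proof}
Choose $q_0>0$ with $m'(q_0)>0$, and set
$$\mathcal Z(\zeta)=\int_{q_0}^\infty\frac{m'(q)}{q-\zeta}\,dq,\qquad\Im\zeta>0 .$$
This function extends continuously to $(q_0,\infty)$, where $\Im\mathcal Z=\pi m'$. Let $[q_-,q_+]$ be a connected component of the set where $m$ attains its maximum over $[q_0,\infty)$. Then $q_->q_0$, and for $\zeta\in[q_-,q_+]$ an integration by parts gives
$$\mathcal Z(\zeta)=\frac{m(q_0)-m(\zeta)}{\zeta-q_0}+\int_{q_0}^\infty\frac{m(q)-m(\zeta)}{(q-\zeta)^2}\,dq<0 .$$
There are points arbitrarily close to $q_-$ where $m'>0$, and points arbitrarily close to $q_+$ where $m'<0$. So on a suitable segment slightly above the real axis, $\Re\mathcal Z<0$ and $\Im\mathcal Z$ changes sign. Hence $\mathcal Z(\zeta_0)<0$ for some $\zeta_0$ with $\Im\zeta_0>0$.

Take $u=-\sqrt{q_0}$ and $b=4\pi^2h|\mathcal Z(\zeta_0)|$. With $q=|v|^2$ we have $\partial_u\mu=2um'(q)$ and $dv_\perp=\pi\,dq$. As $h\to0$, therefore,
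$$\Delta_1(e^{ibu\zeta},u)\longrightarrow1+\frac{\mathcal Z(\zeta)}{|\mathcal Z(\zeta_0)|},$$
locally uniformly in $\Im\zeta>0$. The limit vanishes at $\zeta_0$ and is not constant. Hurwitz's theorem gives a root near $\zeta_0$, and $|e^{ibu\zeta}|>1$ there because $u<0$.
\end{proof}

We now fix $k_0$ and $b$. All roots satisfy $|\theta|\le1+C\ell^{-2}$. Let $\Theta\in(1,\infty)$ be the supremum of their moduli over all $\ell$ and $u$, and put
$$\kappa=\frac1{10(p+1)} .$$

\begin{lemma}\label{l-power}
There is $A_0\ge1$ such that, with $A_j=A_0(j+1)$, for $i\ge j\ge0$ and $1\le\lambda\le2$,
$$\|g\circ\Sigma_0^{-1}\|_{A_j,\lambda}\le\|g\|_{A_{j+1},\lambda},\qquad\|L^{i-j}g\|_{A_j,\lambda}\le C\Theta^{(1+\kappa)(i-j)}\|g\|_{A_i,\lambda}.$$
\end{lemma}

\begin{proof}
Composition with $\Sigma_0^{-1}$ is the time-one map of $\partial_\tau g_\ell=i\ell\psi g_\ell$, where we may multiply $\psi$ by a Gevrey cutoff. For $\xi=(\ell,\eta)$, $\xi'=(\ell,\eta')$ and $w=e^{\lambda[\xi]^\gamma}$,
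$$|w(\xi)-w(\xi')|\le C([\xi][\xi'])^{(\gamma-1)/2}e^{3|\eta-\eta'|^\gamma}w(\xi').$$
So the commutator in the energy estimate is at most $C|\ell|\,\|[\xi]^{(\gamma-1)/2}g_\ell\|^2$. Since $\partial_Aw=\gamma\lambda|\ell|[\xi]^{\gamma-1}w$, it is absorbed if $A$ decreases at a large constant rate $A_0$. This proves the first bound.

By \eqref{e-L}, the map $L$ from $\|\cdot\|_{A_{j+1},\lambda}$ to $\|\cdot\|_{A_j,\lambda}$ then has norm at most $1+C\ell^{-2}$ on the mode $\ell\ne0$. This is at most $\Theta$ except for finitely many $\ell$. For those, we keep $A$ fixed and use Cauchy's formula on the circle $|\theta|=\Theta^{1+\kappa}$. There the resolvent
$$g\mapsto\frac{g}{\theta-e^{i\ell\psi}}+\frac{g_{\ell,\theta}}{\Delta_\ell(\theta,u)}\int\frac{g}{\theta-e^{i\ell\psi}}\,dv_\perp$$
has Gevrey coefficients, so it is bounded uniformly in $A$.
\end{proof}

Among the triples $(\ell,u,\theta)$ with $\ell>0$, $\Delta_\ell(\theta,u)=0$ and $|\theta|>\Theta^{1-\kappa/2}$, choose one for which the multiplicity $n$ of the root is least. Negative $\ell$ give the conjugate roots, so such triples exist. By minimality, for nearby $u$ there is a single nearby root, of multiplicity $n$. It is a simple root of $\partial_\theta^{n-1}\Delta_\ell$, hence a Gevrey function $\theta(u)$ on a small compact interval $I$. We have $0\notin I$, since $\Delta_\ell(\cdot,0)=1$.

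Let $\chi_I\ge0$ be a nonzero Gevrey function supported in $I$, and define
$$\Gamma_j^+=\Re\Big[(1+i)\,\chi_I\,D_\ell\,\theta^{-j}\,g_{\ell,\theta}\,e^{i\ell z}\Big]_{\theta=\theta(u)},\qquad\Gamma_j(z,v)=\Gamma^+_j(z,v)+\Gamma^+_j(-z,-v).$$
Then $L\Gamma_j=\Gamma_{j-1}$. Writing $\theta(u)^{-j}$ as a Cauchy integral over the circle of radius $\Theta^{-1+\kappa/2}$ gives
\begin{equation}\label{e-Gamma}
\|\Gamma_j\|_{A_j,2}\le Ce^{Cj^\gamma}\Theta^{-(1-\kappa/2)j}\le C\delta_j,\qquad\delta_j:=\Theta^{-(1-\kappa)j}.
\end{equation}
By \eqref{e-rholin} and the continuity equation, the linear solution with $g_-=\Gamma_0$ satisfies, at $s=0$,
\begin{equation}\label{e-linmoments}
\rho^{\rm lin}=2\cos(\ell y)\int\chi_I\,du,\qquad j_1^{\rm lin}=-2\sin(\ell y)\int u\chi_I\,du .
\end{equation}
Both integrals are nonzero.

\subsection{An unstable orbit}

We follow $N+1$ bursts, where
$$N=\Big\lceil\frac{2(p+1)|\log\eps|}{\log\Theta}\Big\rceil,\qquad\text{so that}\qquad\delta_N\le\eps^{9(p+1)/5},\quad Q:=\Theta^{3\kappa N}\le C\eps^{-3/5}.$$
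They are numbered backwards, from $j=N$ to $j=0$. For burst $j$ we use the parameters
$$A_j,\qquad\lambda_j=2-\frac1{2(j+2)},\qquad d_j=\frac{\lambda_j-\lambda_{j-1}}2\sim\jp j^{-2},$$
and we write $\|\cdot\|_j=\|\cdot\|_{A_j,\lambda_j}$. Constants may now depend on $p$, but not on $\eps$ or $j$.

Let $\sigma>0$ be small and independent of $\eps$. Let $0\le\mathfrak m\le\sigma\delta_N$ be a mass defect, to be chosen in Section \ref{ss-end}. Let $\mu_1\ge0$ be a radial Gevrey function supported in $\{|v|\le R-2\}$ and equal to one on the support of $\mu$. We set
$$g_N=\sigma\Gamma_N+\bar g,\qquad\bar g=\sigma\|\Gamma_N\|_{L^\infty}\Big(\mu_1-\mu\int\mu_1\,dv\Big)-\mathfrak m\,\mu .$$
Then $\mu+g_N$ is nonnegative and has mass $1-\mathfrak m$. Moreover $L\bar g=\bar g$ and $\|\bar g\|_j\le C\sigma\delta_N$. For $j\ge1$, let $\mu+g_{j-1}$ be the image of $\mu+g_j$ by the return map, defined through Proposition \ref{p-burst}(i).

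\begin{lemma}\label{l-orbit}
If $\sigma$ is small, all the bursts are defined, and
$$\|g_j\|_j\le C\sigma\delta_j,\qquad\|g_j-\sigma\Gamma_j-\bar g\|_j\le C\sigma^2\delta_j\qquad(0\le j\le N).$$
\end{lemma}

\begin{proof}
We argue by descending induction. Suppose that $\|g_i\|_i\le C_1\sigma\delta_i$ for $i>j$. For small $\sigma$, the smallness condition of Proposition \ref{p-burst} holds for these $i$, and the total change of velocity is less than one. By that proposition and Lemma \ref{l-power},
$$\|g_{i-1}-Lg_i\|_{i-1}\le C\jp i^CC_1^2\sigma^2\delta_i^2 .$$
Duhamel's formula then gives
$$\|g_j-\sigma\Gamma_j-\bar g\|_j\le CC_1^2\sigma^2\sum_{i>j}\jp i^C\Theta^{(1+\kappa)(i-j)}\delta_i^2\le CC_1^2\sigma^2\delta_j,$$
since $\kappa<\frac13$. By \eqref{e-Gamma} the induction closes, if we take $C_1$ large and then $\sigma$ small.
\end{proof}

\subsection{Error estimates}\label{ss-error}

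We next correct the orbit to all orders in $\nu$. Burst $j$ is centered at the rescaled time $2\pi(N-j)/\omega$, and $s$ now denotes the time from that center. We look for formal series
$$F^j=\sum_{n\ge0}\nu^nF^j_n,\qquad\cE^j=\sum_{n\ge0}\nu^n\cE^j_n,\qquad a^j=\sum_{n\ge1}\nu^na^j_n,$$
with $F^j_0$ given by Lemma \ref{l-orbit}, which solve \eqref{e-fields}, \eqref{e-profile}, \eqref{e-moments} and the matching conditions
\begin{equation}\label{e-match}
F^N(-\infty)=\mu+g_N,\qquad F^{j-1}(-\infty)=F^j(+\infty)\circ\Sigma_\nu^{-1}.
\end{equation}
Terms of order $n\ge1$ are measured with all radii lowered by $\frac12-\frac1{4n}$. We write $\rho_n^j$ for the density of order $n$.

\begin{lemma}\label{l-corr}
Such series exist, and for $n\ge1$,
\begin{equation}\label{e-corr}
\|F^j_n\|_Y+\|\rho^j_n\|_Z+\|a^j_n\|_Z\le C_n\jp j^{C_n}Q^n\delta_j .
\end{equation}
\end{lemma}

\begin{proof}
Assume this for all orders less than $n$. The loss of radius from order $n-1$ to order $n$ absorbs any number of derivatives in $(z,v)$. It also absorbs any power of $s$ that multiplies a field, or a Fourier transform evaluated at $\xi_\ell(s)$ with $\ell\ne0$. Derivatives in $s$ are reduced to such terms by the equations.

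The second equation in \eqref{e-fields} determines $a^j_n$ from lower orders. The pair $(F^j_n,\rho^j_n)$ must then solve the problem of Proposition \ref{p-burst}(ii). The term $r$ comes from expanding \eqref{e-moments}, and is linear in the lower order profiles. The term $S$ comes from expanding \eqref{e-profile}, and is a sum of products of a known field and a derivative of a lower order profile, with polynomial coefficients. The matching condition is
$$F_n^{j-1}(-\infty)=\big(F^j_n(+\infty)+R^j_n\big)\circ\Sigma_0^{-1},$$
where $R^j_n$ is linear in derivatives of the lower order profiles at $+\infty$. All these terms have the required supports.

Since $\mu$ solves all the equations for every $\nu$, no term involves $\mu$ alone. The terms that are linear in the perturbation involve orders at most $n-1$, and the quadratic terms involve orders with sum at most $n$. Hence $r$, $S$ and $R^j_n$ are bounded in the relevant norms by
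$$\cN_j=C_n\jp j^{C_n}\big(Q^{n-1}\delta_j+Q^n\delta_j^2\big).$$
Put $x_j=\Theta^{(1+\kappa)j}\|F^j_n(-\infty)\|_j$. Proposition \ref{p-burst}(ii), Lemma \ref{l-power} and Duhamel's formula give
$$x_j\le C\sum_{j<i\le N}\jp i^C\big(\delta_ix_i+\Theta^{(1+\kappa)i}\cN_i\big).$$
The terms containing $\cN_i$ add up to at most $C_n(N^{C_n}\Theta^{2\kappa N}Q^{n-1}+Q^n)\le C_n'Q^n$. As $\sum\jp i^C\delta_i$ converges, the discrete Gronwall lemma gives $x_j\le C_nQ^n$. Now \eqref{e-corr} follows from Proposition \ref{p-burst}(ii).
\end{proof}

In the next statement, negligible means $O(\eps^n)$ for all $n$, with all derivatives. Let $t_\eps=2\pi N/(k_0\omega)$, which is $O(\eps^{-2}|\log\eps|)$.

\begin{proposition}\label{p-app}
There are functions $\cE,a$ on $\R\times\T$, all of whose derivatives are bounded uniformly in $\eps$, and a solution $f^a\ge0$ of the Vlasov equation in the corresponding field $(E^a,B^a)$, such that the following hold uniformly in $\mathfrak m$.
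\begin{itemize}
\item[(a)] $f^a$ has mass $1-\mathfrak m$ and uniformly bounded support. The Maxwell equations with background density $1-\mathfrak m$ hold on $[0,t_\eps]$ up to negligible errors.
\item[(b)] For bounded velocities and times $O(t_\eps)$, the derivatives of order $r\ge1$ of the flow and of $f^a$ are at most $C_r\eps^{-Cr}$.
\item[(c)] At $t=0$, $(f^a-\mu,E^a,B^a-\eps B_*e_3)=O(\eps^{p+1})$ in every $H^S$. At the final time, $f^a(t_\eps,x,v)=F^0_0(0,k_0x_1,v)+O(\eps)$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{e-corr} and the bound on $Q$, the term of order $n$ in each series is $O(\eps^n\delta_j)$. Truncate the series at order $n$.

For $|s|\le2\eps^{-1/2}$ we have $\nu\jp s^2=O(\eps)$. By Taylor's formula, the errors in \eqref{e-fields}, \eqref{e-profile}, \eqref{e-moments} and \eqref{e-match} are $O(\eps^{n-C(r)})$ in $C^r$, with $C(r)$ independent of $n$.

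For $\eps^{-1/2}\le|s|\le\pi/\omega$, the fields and $\partial_sF^j$ are negligible, since they decay faster than any power of $s$. The nonzero modes of the moments are negligible too. Indeed, by \eqref{e-gyro},
$$X=z+\frac{u\sin\omega s+v_2(1-\cos\omega s)}\omega+\tilde X(s,v),$$
where all the $v$-derivatives of $\tilde X$ are bounded. The $v$-gradient of the middle term has length $\frac2\omega|\sin\frac{\omega s}2|\ge\frac2\pi|s|$. So each integration by parts in $v$ in \eqref{e-moments} gains a factor $|s|^{-1}$.

We cut off the fields smoothly between $|s|=\eps^{-1/2}$ and $|s|=2\eps^{-1/2}$, and let $n=n(\eps)$ tend to infinity slowly enough. All the errors are then negligible, and the uniform bounds are preserved. Let $f^a$ be the exact solution of the Vlasov equation in this field whose profile is $\mu+g_N$ before the first burst.

In profile coordinates, the flow is a composition of $O(N)$ maps, namely bursts and copies of $\Sigma_\nu$, each bounded in $C^r$ uniformly in $\eps$. Its derivatives of order $r$ are therefore at most $C_rC^{Nr}$. With \eqref{e-gyro}, this gives (b). By Duhamel's formula, $f^a$ differs from the truncated series by a negligible function. Hence \eqref{e-fields} holds up to negligible errors. So does the first component of Amp\`ere's law, by the continuity equation and because $j$ has mean zero. This proves (a) and (c).
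\end{proof}

\subsection{Nonlinear instability}\label{ss-end}

We can now prove Theorem \ref{t-main}. The change of variables
$$t'=t/\eps,\qquad v'=\eps v,\qquad f'=f/\eps,\qquad(E',B')=\eps^2(E,B)$$
turns \eqref{VM} into (VM$_1$), and multiplies masses by $\eps^2$. Take $\Lambda=\eps^{-C_*}$, where $C_*$ is large and independent of $\mathfrak m$. By Proposition \ref{p-app}, the approximate solution satisfies assumptions (i) and (ii) of Theorem \ref{t-shadow}. It satisfies (iii) by the symmetries, and because each $t'$-derivative of the field gains a factor $\eps$.

Apply Theorem \ref{t-shadow} with a large exponent $p'$ in place of $p$. The number $n_*\ge p'$ depends only on $S$ and $p'$, so we may choose $\mathfrak m=\eps^{-2}\Lambda^{-n_*}$, which is less than $\sigma\delta_N$. We obtain a smooth nonnegative solution of mass exactly one, that is, a solution of \eqref{VM}. If $p'$ is large enough, it stays within $\eps^{p+1}$ of the approximate solution on $[0,t_\eps]$, in the norms of \eqref{e-data}. We may assume $S\ge5$. Then \eqref{e-data} follows from Proposition \ref{p-app}(c).

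By Lemma \ref{l-orbit}, Proposition \ref{p-burst}(i) and \eqref{e-linmoments}, at time $t_\eps$ we have
\begin{align*}
\rho^\eps-1&=2\sigma\cos(k_0\ell x_1)\int\chi_I\,du+O(\sigma^2)+o(1),\\
j_1^\eps&=-2\sigma\sin(k_0\ell x_1)\int u\chi_I\,du+O(\sigma^2)+o(1).
\end{align*}
The numbers $\sigma$, $k_0$ and $\ell$ do not depend on $\eps$. For small $\sigma$ this gives the lower bounds on $\rho^\eps$ and $j^\eps$ in \eqref{e-growth}. The bound on $E^\eps$ follows from Gauss's law. The bound on $f^\eps-\mu$ follows by testing against $\cos(k_0\ell x_1)\chi(v)$. \qed

\section{Shadowing of approximate solutions}\label{s-shadow}

This section proves Theorem \ref{t-shadow}. The idea of choosing the field first, and then adding fast particles that generate it, appears in the controllability results of Glass \cite{Gl} and of Glass and Han-Kwan \cite{GH}. Here the only control is the initial datum, and free particles can only produce currents with subluminal spectrum. To reach the other frequencies we first add three small auxiliary waves to the approximate solution, in the spirit of Coron's return method \cite{Cor}.

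We may assume that $S\ge5$ is an integer. We use parameters
$$\Lambda^3\le M\ll K\ll P\ll\beta^{-1},\qquad K\in\mathbb N,$$
each of which is essentially a large power of the previous one, and a large integer $n$ with $P^{-n}\le\beta^3$. All the exponents denoted by $C$, and hence all these powers, depend only on $S$ and $p$. The exponents $C$ do not depend on $n$. The \emph{spectrum} of a function of $(t,x)$ is the set of frequencies $(k,\omega)$ in its decomposition into waves $e^{i(k\cdot x-\omega t)}$.

\subsection{Currents carried by fast particles}

Let $\zeta(t)$ be the convolution of the indicator function of $[-2\Lambda^3,2\Lambda^3]$ with $\Lambda^{-2}\phi(t/\Lambda^2)$, where $\phi$ is a Schwartz function of integral one with compactly supported Fourier transform. Then $\zeta-1$ is negligible for $|t|\le\Lambda^3$. Let $F^\flat$ be obtained from $F^a$ by smoothly cutting off the frequencies larger than $M$ and multiplying by $\zeta$. Under (iii), we also cut off the time frequencies larger than $\Lambda^{-\theta/2}$. In both cases $F^\flat-F^a$ is negligible on $[-1,T+1]$.

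The added particles live on two \emph{shells}, $P'=P$ (inner) and $P'=P^2$ (outer). On a shell we write the distribution function as $P'^{-3}G(t,x,w)$, with $w=v/P'$ and $1\le|w|\le4$. With $D=\partial_t+\hat v\cdot\nabla_x$, the Vlasov equation becomes
$$DG=-\frac1{P'}(E+\hat v\times B)\cdot\nabla_wG .$$
Its characteristics are nearly free. We say that $G$ has \emph{size} $A$ if
$$|\partial_{t,x}^{\alpha}\partial_w^{\alpha'}G|\le C_{\alpha,\alpha'}A\,K^{|\alpha|+2|\alpha'|}\jp{t/K}^{C_{\alpha,\alpha'}}\qquad\text{for all }\alpha,\alpha',$$
and we use the same word for functions of $(t,x)$. Define
$$\cK G=-\frac1{P'}\int_0^\infty\big[(E^\flat+\hat v\times B^\flat)\cdot\nabla_wG\big](t-s,x-s\hat v,w)\,ds,\qquad\cR=\sum_{i=0}^{3n}\cK^i .$$
The operator $\cK$ multiplies sizes by $K^4/P'$, adds the spectrum of $F^\flat$ to that of $G$, and does not enlarge the support in $w$. Moreover $\cK G$ has zero mass, and its moments satisfy $\partial_t\rho+\nabla\cdot j=0$. If $DG=0$ and $G$ has size $A$, then $\cR G$ solves the Vlasov equation with field $F^a$ up to $O(AP^{-n})$. Here and below, such errors are measured in $C^{S+1}$ on $[0,T]$.

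Fix $\frac12<\tau<\tau_1<1$ such that $|\hat v|<\tau$ for $|v|\le R$. We call a spectrum \emph{subluminal} if, after adding to it any fixed multiple of the ball of radius $M$, it lies in
\begin{equation}\label{e-cone}
\{k\ne0,\ |\omega|\le\tau_1|k|,\ |k|=O(K)\}
\end{equation}
for large $\Lambda$. We fix a nonzero smooth radial function $\chi_0(w)\ge0$ supported in $2\le|w|\le3$.

\begin{lemma}\label{l-antenna}
Let $(\rho,j)$ have size $A$ and subluminal spectrum, and satisfy $\partial_t\rho+\nabla\cdot j=0$ up to $O(AP^{-n-1})$. There is a function $G$ on the outer shell, linear in $(\rho,j)$, of size $AK^C$, of zero mass and supported in $2\le|w|\le3$, which solves the Vlasov equation with field $F^a$ and has moments $(\rho,j)$, both up to $O(AP^{-n})$. Its spectrum is within $O(M)$ of that of $(\rho,j)$.

Under {\rm(iii)}, the same holds if the spectrum lies in $\{|k|=O(M),\,|\omega|=o(1)\}$, $\rho$ is even in $x$ with mean zero, and $j$ is odd.
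\end{lemma}

\begin{proof}
Let $m_0$ and $m_2$ be the densities of the images of the measures $\chi_0\,dw$ and $\hat v_2^2\chi_0\,dw$ under the map $w\mapsto\hat v_1$. They are smooth and positive on $[-\tau_1,\tau_1]$, uniformly in $P$. Write
$$\zeta(t)\,(\rho_k,j_k^\perp)(t)=\int(\tilde\rho_k,\tilde\jmath_k)(\omega)e^{-i\omega t}d\omega,$$
where $j_k^\perp$ is the part of the Fourier coefficient $j_k$ orthogonal to $k$. Set
$$G_0=\sum_ke^{ik\cdot(x-t\hat v)}\chi_0(w)\,|k|\left[\frac{\tilde\rho_k(\omega)}{m_0(\omega/|k|)}+\frac{\tilde\jmath_k(\omega)\cdot\hat v}{m_2(\omega/|k|)}\right]_{\omega=k\cdot\hat v}.$$
Then $DG_0=0$ and $G_0$ has size $AK^C$. By rotation invariance about $k$, its density and transverse current are $\zeta\rho$ and $\zeta j^\perp$. The longitudinal current is then correct by the continuity equation.

The moments of $\cR G_0-G_0$ satisfy the assumptions of the lemma, with size $AK^C/P^2\le A/P$. We cancel them in the same way, and stop after $n+1$ steps.

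In the last case of the statement, all functions can be taken invariant under $(x,w)\mapsto(-x,-w)$, a symmetry that commutes with $\cK$. So all the moments to be cancelled have mean zero. Their time frequencies remain $o(1)$, hence their spectra lie in \eqref{e-cone}, and the same proof applies.
\end{proof}

\subsection{The auxiliary waves}

For $i=1,2,3$ let $K_i=K_0^iK$ and $\varphi_i=K_i(x_i-\tau t)$. The fixed integer $K_0$ is chosen so large that all nonzero frequencies among those of $\pm\varphi_i$ and $\pm\varphi_i\pm\varphi_{i'}$ are subluminal. Let $\chi(t)$ be smooth, equal to $0$ for $t\le-1$ and to $1$ for $t\ge0$. We put
$$E^1=\sum_{i=1}^3e_i\cos\varphi_i,\qquad F^1=(E^1,0),\qquad F^\beta=F^a+\beta\chi F^1 .$$
This field satisfies the homogeneous Maxwell equations. Let $\cK^1$ be defined like $\cK$, with $\zeta F^1$ in place of $F^\flat$. Suppose that $G$ has size $A$ and solves the Vlasov equation with field $F^a$ up to $O(AP^{-n})$. Then
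\begin{equation}\label{e-first}
G+\beta\cR\cK^1G\quad\text{solves it with field $F^\beta$, up to }O(AP^C\beta^2).
\end{equation}

We shall use the following estimate. Let $F'$ have norm at most $\beta^{1/2}$ in $L^\infty H^S$, and let $g$ solve the Vlasov equation with field $F^a+F'$ and source $\mathsf s$. Then
\begin{equation}\label{e-stab}
\sup_t\|g\|_{H^S}\le\Lambda^C\big(\|g(0)\|_{H^S}+\|\mathsf s\|_{L^1H^S}\big)
\end{equation}
if $g$ is supported within $1/\Lambda$ of the support of $f^a$. On the shells the same holds with $P^C$ in place of $\Lambda^C$. To see this, compose $g$ with the flow of $F^a$. By (i), what remains is a transport equation whose vector field is $O(P^C\beta^{1/2})$ in $H^S$, and the usual energy estimate applies. Characteristics move by at most $P^C\beta^{1/2}$, so the support condition will always hold below. The estimate is also valid with $S+1$ in place of $S$.

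\begin{lemma}\label{l-pump}
There is a solution $f^\beta=f_{\rm b}+f_{\rm sh}$ of the Vlasov equation with field $F^\beta$ such that the Maxwell equations hold up to $O(P^C\beta^2)$ in $L^\infty(0,T;H^S)$. Here $f_{\rm b}$ is the solution equal to $f^a$ at $t=-1$, and $f_{\rm sh}=O(P^C\beta^{1/2})$ lives on the shells. Under {\rm(iii)}, $f_{\rm sh}$ is nonnegative and has mass $\beta^{1/2}$, and at $t=0$ it satisfies $G\ge c\beta^{1/2}$ for $2\le|w|\le3$ on both shells.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the Vlasov operator with field $F^a$. We have $f_{\rm b}=f^a+\beta f^1+O(P^C\beta^2)$, where $\mathcal Vf^1=-\chi E^1\cdot\nabla_vf^a$ and $f^1(-1)=0$. Since $\hat v_i-\tau$ stays away from zero on the support of $f^a$,
$$f^1\sim\Re\sum_ie^{i\varphi_i}\sum_{l\ge0}f_{i,l},\qquad f_{i,0}=\frac{-\chi\,\partial_{v_i}f^a}{iK_i(\hat v_i-\tau)},\qquad f_{i,l+1}=\frac{-\mathcal Vf_{i,l}}{iK_i(\hat v_i-\tau)} .$$
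Each step gains a factor $\Lambda^C/K$, so finitely many terms give any required accuracy. Each derivative of an amplitude costs only a factor $\Lambda$, so the frequencies larger than $M$ in the amplitudes are negligible. Thus, on $[0,T]$ and to any accuracy, the moments of $f^1$ have size $K^C$ and subluminal spectrum. The same is true of the sources $(\nabla\cdot E^1,-\partial_tE^1)$ that $F^1$ requires. We produce $\beta$ times their difference by Lemma \ref{l-antenna}. The effect of $\beta F^1$ on this correction is $O(P^C\beta^2)$. Taking exact solutions with the same data at $t=0$, and using \eqref{e-stab}, proves the lemma without the sign condition.

Under (iii) we add a positive background. Let $\chi_1(w)\ge0$ be smooth and radial, of integral $\frac12$, supported in $1<|w|<4$ and positive on $2\le|w|\le3$. On each shell, let $G_*\ge0$ be the exact solution with field $F^\flat+\beta\zeta F^1$ and $G_*(-\infty)=\chi_1$. Then
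$$G_*=\cR\chi_1+\beta\cR\cK^1\cR\chi_1+O(P^C\beta^2).$$
The function $\chi_1$ has constant density and no current. The moments of $\cR\chi_1-\chi_1$ have size $K^C/P$ and fall under the last case of Lemma \ref{l-antenna}. So they are cancelled by a function $G_\circ$ of size $K^C/P$. By \eqref{e-first}, $G_*+G_\circ+\beta\cR\cK^1G_\circ$ is an approximate solution with field $F^\beta$. Its moments of order $\beta$ have subluminal spectrum, and we cancel them by Lemma \ref{l-antenna} once more.

Up to $O(P^C\beta^2)$, the result solves the Vlasov equation, has constant density and carries no current. Its total mass is one. We multiply it by $\beta^{1/2}$ and add it to the first correction. All the corrections are supported in $2\le|w|\le3$, where they are much smaller than $\beta^{1/2}G_*$. This gives the sign conditions.
\end{proof}

The auxiliary waves make all low frequency currents accessible.

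\begin{lemma}\label{l-control}
Let $J$ be a vector field on $\R\times\T^3$, with $\|J\|_{L^2}\le1$ and with frequencies at most $2M$. There is a solution $q[J]$ of the Vlasov equation with field $F^\beta$, linear in $J$, of zero mass, and initially supported in $2\le|w|\le3$ on the shells, such that $\|q[J]\|_{L^\infty H^{S+1}}\le P^C\beta^{-1}$ and
$$\big\|j[q[J]]-J\big\|_{L^\infty(0,T;H^S)}+\big\|\rho[q[J]](0)\big\|_{H^S}\le\frac{M^C}K+\frac{K^C}P+P^C\beta .$$
\end{lemma}

\begin{proof}
On the inner shell, put $\varpi_i=\chi_0(w)\,\delta(\hat v_i-\tau)$ and $c_*=\int\varpi_i\,\partial_{w_i}\hat v_i\,dw$. This number does not depend on $i$ and is bounded below. Define $\Xi=c_*^{-1}\zeta(\Lambda t)\int_0^tJ\,dt'$ and
$$G_0=\sum_{i=1}^3\frac{PK_i}\pi\,\chi_0(w)\,\Re\int_\R\big(e^{i\varphi_i}D^2\Xi_i\big)(t-s,x-s\hat v,w)\,ds .$$
Then $DG_0=0$, $G_0$ has size $PK^C$, and its spectrum is within $O(M)$ of the frequencies of the $\pm\varphi_i$. By Lemma \ref{l-antenna}, the moments of $\cR G_0$ are cancelled by a function of size $PK^C$ on the outer shell. Let $G$ be the sum of $\cR G_0$ and this function. Since $P'=P^2$ on the outer shell,
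$$\cR\cK^1G=\cK^1G_0+O(K^C/P).$$

We compute the moments of $\cK^1G_0$. The product of $E^1$ and $G_0$ has a part with frequencies $O(M)$, and a part with frequencies near the nonzero frequencies of $\pm\varphi_i\pm\varphi_{i'}$. The second part gives moments of size $K^C$ with subluminal spectrum. We cancel them by a function $G'$ from Lemma \ref{l-antenna}. The first part gives a function $G_1$ that vanishes at $t=-\infty$ and solves
$$DG_1=-\zeta\sum_i\partial_{w_i}N_i,\qquad N_i=\frac{K_i}{2\pi}\,\chi_0\,\Re\int_\R(D^2\Xi_i)(t-s,x-s\hat v,w)\,e^{-iK_is(\hat v_i-\tau)}ds .$$
By Fourier inversion in the variables $(s,\hat v_i)$,
$$N_i=\varpi_iD^2\Xi_i+O(M^C/K)$$
when tested against a function of $w$ whose first few derivatives are $O(M^C)$. The moments of $G_1$ on $[0,T]$ involve only such test functions, up to negligible tails. Also $\zeta\Xi-\Xi$ is negligible. Thus, up to $O(M^C/K)$, the moments of $G_1$ are those of the solution of $D\tilde G=-\sum_i\partial_{w_i}(\varpi_iD^2\Xi_i)$ that vanishes at $-\infty$. This solution is
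$$\tilde G=-\sum_i\Big[\partial_{w_i}(\varpi_iD\Xi_i)+\varpi_i\,\partial_{w_i}\hat v\cdot\nabla\Xi_i\Big],$$
and its current is
$$\sum_i\int\varpi_i\Big[\partial_{w_i}\hat v\;\partial_t\Xi_i+\partial_{w_i}\hat v\,(\hat v\cdot\nabla\Xi_i)-\hat v\,(\partial_{w_i}\hat v\cdot\nabla\Xi_i)\Big]dw .$$
The vector $\partial_{w_i}\hat v$ is a radial multiple of $e_i-\hat v_i\hat v$. By rotation invariance about $e_i$, the last two terms cancel and the first gives $c_*e_i\partial_t\Xi_i$. So the current is $c_*\partial_t\Xi$, which equals $J$ on $[0,T]$ up to a negligible error. Likewise the density is $-c_*\nabla\cdot\Xi$, which vanishes at $t=0$.

By \eqref{e-first}, $\beta^{-1}G+\cR\cK^1G+G'$ solves the Vlasov equation with field $F^\beta$ up to $O(P^C\beta)$. Let $q[J]$ be the exact solution with the same value at $t=0$. The conclusion follows from \eqref{e-stab}.
\end{proof}

\subsection{The fixed point}

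We look for a solution with field $F^\beta+F'$, where $F'=(E',B')$ is continuous in time and
$$\|F'\|_{L^\infty(0,T;H^S)}\le\eta:=\beta^{7/4}.$$
Given $F'$, let $f_{\rm b}+g$ be the solution of the Vlasov equation with this field and $g(0)=0$. By \eqref{e-stab}, $\|g\|_{L^\infty H^S}\le\Lambda^C\eta$. For $|\alpha|\le S$ we have
$$D\partial_x^\alpha g=\nabla_v\cdot H_\alpha,\qquad\|H_\alpha\|_{L^2}\le\Lambda^C\eta .$$
Extend $g$ by zero for $t<0$ and by free transport for $t>T$, and cut it off smoothly between $T$ and $T+1$.

We recall the averaging lemma of DiPerna and Lions \cite{DL}; see \cite{Rein} for the relativistic case. If $Dg=H_0+\nabla_v\cdot H$, where $g,H_0,H\in L^2_{t,x,v}$ are supported in a fixed ball in $v$, then smooth velocity averages of $g$ are bounded in $H^{1/4}_{t,x}$ by these $L^2$ norms. Let $\Pi$ be a smooth cutoff to space-time frequencies at most $2M$, equal to one up to $M$. The lemma gives
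\begin{equation}\label{e-avg}
\|(1-\Pi)j[g]\|_{L^2H^S}\le\Lambda^CM^{-1/4}\eta .
\end{equation}

We cancel the low frequencies with $q=q[-\Pi j[g]]$, which is $O(P^C\beta^{3/4})$. Let $f$ be the solution of the Vlasov equation with field $F^\beta+F'$ and initial datum $f^\beta(0)+q(0)$. By \eqref{e-stab} on the shells,
\begin{equation}\label{e-decomp}
f=f^\beta+g+q+O(P^C\beta^{1/2}\eta).
\end{equation}
Define $\Phi(F')=(E'',B'')$ as the solution of
$$\partial_tE''-\nabla\times B''=-j[f]-\partial_tE^\beta+\nabla\times B^\beta,\qquad\partial_tB''+\nabla\times E''=0,$$
where $B''(0)=0$, and $E''(0)$ is the gradient field for which $E^\beta+E''$ satisfies Gauss's law at $t=0$. The energy estimate for the Maxwell equations, with Lemmas \ref{l-pump} and \ref{l-control}, \eqref{e-avg} and \eqref{e-decomp}, gives
$$\|\Phi(F')\|_{L^\infty H^S}\le P^C\beta^2+\eta\Big(\Lambda^CM^{-1/4}+\frac{M^C}K+\frac{K^C}P+P^C\beta^{1/2}\Big).$$
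Choosing successively $M$, $K$, $P$ and $\beta$, we make the right-hand side at most $\eta$.

The time derivative of $\Phi(F')$ is bounded in $L^\infty H^{S-1}$, uniformly on the ball of radius $\eta$. So $\Phi$ maps this ball into a subset that is relatively compact in $C([0,T];H^{S-1})$. The map is continuous in that topology, by the continuous dependence of the characteristics on the field. Schauder's theorem gives a fixed point. The divergence constraints propagate, so $(f,F^\beta+F')$ solves (VM$_1$). Its data are smooth, its field is Lipschitz and its support in $v$ is bounded, hence it is smooth.

The difference from $(f^a,F^a)$ is $O(P^C\beta^{1/2})$ in $H^S$, and $f$ is supported in $\{|v|\le5P^2\}$. This gives the stated estimate if $\beta$ is small enough. Under (iii), $f_{\rm b}\ge0$, and $|q(0)|\le f_{\rm sh}(0)$ by Lemma \ref{l-pump}, so $f\ge0$. The added mass is $\beta^{1/2}=:\Lambda^{-n_*}$. Theorem \ref{t-shadow} is proved. \qed

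\section{Loss of quasineutrality}\label{s-QN}

We prove Corollary \ref{c-QN} with the rescaling used in \cite{HKN}. Let $1/\eps$ be an integer, and take the solution of Theorem \ref{t-main} with $p+S+2$ in place of $p$. Set
$$f(t,x,v)=f^\eps\Big(\frac t\eps,\frac x\eps,v\Big),\qquad E(t,x)=\frac1\eps E^\eps\Big(\frac t\eps,\frac x\eps\Big),\qquad B(t,x)=B^\eps\Big(\frac t\eps,\frac x\eps\Big).$$
These functions are defined on $\T^3$ and solve \eqref{QN}. The change of variables multiplies $H^S$ norms by at most $\eps^{-S}$, so \eqref{e-data} holds. It preserves $L^2$ norms, so the lower bounds follow from \eqref{e-growth} at the time $\eps t_\eps=O(\eps^{-1}|\log\eps|)$. \qed

\begin{thebibliography}{99}

\bibitem{AU} K.~Asano and S.~Ukai. On the Vlasov-Poisson limit of the Vlasov-Maxwell equation. In {\em Patterns and waves}, pages 369--383. North-Holland, 1986.

\bibitem{BR} D.~E. Baldwin and G.~Rowlands. Plasma oscillations perpendicular to a weak magnetic field. {\em Phys. Fluids}, 9, 1966.

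\bibitem{Bar} A.~Baradat. Nonlinear instability in Vlasov type equations around rough velocity profiles. arXiv:1811.01350.

\bibitem{BEH} A.~Baradat, L.~Ertzbischoff, and D.~Han-Kwan. Multiphasic formulation of Vlasov equations and applications. arXiv:2609.12659.

\bibitem{Bed} J.~Bedrossian. Nonlinear echoes and Landau damping with insufficient regularity. {\em Tunis. J. Math.}, 3, 2021.

\bibitem{BMM} J.~Bedrossian, N.~Masmoudi, and C.~Mouhot. Landau damping: paraproducts and Gevrey regularity. {\em Ann. PDE}, 2, 2016.

\bibitem{BW} J.~Bedrossian and F.~Wang. The linearized Vlasov and Vlasov-Fokker-Planck equations in a uniform magnetic field. {\em J. Stat. Phys.}, 178, 2020.

\bibitem{BCGIR} D.~Benedetto, E.~Caglioti, A.~Gagnebin, M.~Iacobelli, and S.~Rossi. Scattering problem for Vlasov-type equations on the $d$-dimensional torus with Gevrey data. arXiv:2405.10182.

\bibitem{Cor} J.-M. Coron. {\em Control and nonlinearity}. American Mathematical Society, 2007.

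\bibitem{Deg} P.~Degond. Local existence of solutions of the Vlasov-Maxwell equations and convergence to the Vlasov-Poisson equations for infinite light velocity. {\em Math. Methods Appl. Sci.}, 8:533--558, 1986.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Global weak solutions of Vlasov-Maxwell systems. {\em Comm. Pure Appl. Math.}, 42:729--757, 1989.

\bibitem{GIRR} A.~Gagnebin, M.~Iacobelli, A.~Rege, and S.~Rossi. From relativistic Vlasov-Maxwell to electron-MHD in the quasineutral regime. arXiv:2505.11428.

\bibitem{Gar} C.~S. Gardner. Bound on the energy available from a plasma. {\em Phys. Fluids}, 6, 1963.

\bibitem{Gl} O.~Glass. On the controllability of the Vlasov-Poisson system. {\em J. Differential Equations}, 195, 2003.

\bibitem{GH} O.~Glass and D.~Han-Kwan. On the controllability of the relativistic Vlasov-Maxwell system. {\em J. Math. Pures Appl.}, 103, 2015.

\bibitem{Gre} E.~Grenier. On the nonlinear instability of Euler and Prandtl equations. {\em Comm. Pure Appl. Math.}, 53:1067--1091, 2000.

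\bibitem{GNR} E.~Grenier, T.~T. Nguyen, and I.~Rodnianski. Landau damping for analytic and Gevrey data. {\em Math. Res. Lett.}, 28, 2021.

\bibitem{GS} Y.~Guo and W.~A. Strauss. Nonlinear instability of double-humped equilibria. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 12:339--352, 1995.

\bibitem{HKN} D.~Han-Kwan and T.~T. Nguyen. Nonlinear instability of Vlasov-Maxwell systems in the classical and quasineutral limits. {\em SIAM J. Math. Anal.}, 48, 2016. arXiv:1506.08537.

\bibitem{HKNR} D.~Han-Kwan, T.~T. Nguyen, and F.~Rousset. Long time estimates for the Vlasov-Maxwell system in the non-relativistic limit. {\em Comm. Math. Phys.}, 363, 2018.

\bibitem{IPWW} A.~D. Ionescu, B.~Pausader, X.~Wang, and K.~Widmayer. Nonlinear Landau damping and wave operators in sharp Gevrey spaces. arXiv:2405.04473.

\bibitem{KR} K.-O. Kruse and G.~Rein. A stability result for the relativistic Vlasov-Maxwell system. {\em Arch. Rational Mech. Anal.}, 121, 1992.

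\bibitem{Luo} Y.~Luo. Infinitely many plasma echo cascades and Sobolev norm divergence at the Gevrey-3 threshold. arXiv:2611.25540.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. {\em Acta Math.}, 207:29--201, 2011.

\bibitem{Rein} G.~Rein. Global weak solutions to the relativistic Vlasov-Maxwell system revisited. {\em Commun. Math. Sci.}, 2, 2004.

\bibitem{Sch} J.~Schaeffer. The classical limit of the relativistic Vlasov-Maxwell system. {\em Comm. Math. Phys.}, 104:403--421, 1986.

\bibitem{Smi} M.~Smith. The uniform-in-time electrostatic limit of the linearised Vlasov-Maxwell system: the Poisson equilibrium. arXiv:2609.23908.

\bibitem{SS} A.~I. Sukhorukov and P.~Stubbe. On the Bernstein-Landau paradox. {\em Phys. Plasmas}, 4, 1997.

\bibitem{Twi} R.~Q. Twiss. Radiation transfer and the possibility of negative absorption in radio astronomy. {\em Aust. J. Phys.}, 11, 1958.

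\end{thebibliography}

\end{document}
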